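\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=false]{hyperref}

\title{A Subquadratic Kernel for Minimum Fill-In}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rrule}{Reduction Rule}

\newcommand{\bigO}[1]{\ensuremath{{\mathcal O}(#1)}}
\newcommand{\mfi}{\textsc{Minimum Fill-In}}

\begin{document}

\maketitle
\begin{abstract}
Given a graph $G$ and an integer $k$, the \mfi\ problem asks whether $G$ can be made chordal by adding at most $k$ edges. Kaplan, Shamir, and Tarjan showed that the problem has a kernel with $\bigO{k^3}$ vertices. Natanzon, Shamir, and Sharan [STOC 1998] lowered the bound to $\bigO{k^2}$, and it has remained open whether a subquadratic number of vertices suffices. We show that it does: \mfi\ has a kernel with at most $20k^{3/2}$ vertices. The kernelization is deterministic and does not increase the parameter.
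\end{abstract}

\section{Introduction}

For a graph class $\mathcal{G}$, the $\mathcal{G}$-\textsc{Completion} problem takes a graph $G$ and an integer $k$, and asks for at most $k$ new edges whose addition puts $G$ in $\mathcal{G}$. Such problems, together with their deletion and editing variants, are a standard testing ground for \emph{kernelization}, that is, for polynomial time preprocessing whose output has size bounded in terms of $k$. We refer to Crespelle et al.~\cite{CDFG23} for a survey.

If $\mathcal{G}$ is described by finitely many forbidden induced subgraphs, then all three variants are fixed-parameter tractable~\cite{Cai96}. Polynomial kernels often do not exist, unless $\textsf{coNP}\subseteq\textsf{NP/poly}$~\cite{CaiCai15,KW13}. The obstacle is that one modification may force another, so a solution can travel far from the obstructions of the input. Eiben, Lochet, and Saurabh~\cite{ELS20} overcame this for paw-free graphs with an exchange argument: a solution that travels far uses so many pairs that it can be replaced, at no extra cost, by one that does not.

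We use an exchange argument in a similar spirit for the class of \emph{chordal} graphs, the graphs with no induced cycle of length at least four. The corresponding completion problem is known as \mfi. It originates in Gaussian elimination on sparse symmetric matrices~\cite{Rose72}, and Yannakakis~\cite{Yan81} proved it \textsf{NP}-complete. It was shown to be fixed-parameter tractable by Kaplan, Shamir, and Tarjan~\cite{KST99} and by Cai~\cite{Cai96}, and Fomin and Villanger~\cite{FV13} later solved it in time $2^{\bigO{\sqrt{k}\log k}}+n^{\bigO{1}}$.

Progress on kernels stopped much earlier. The algorithm of Kaplan et al.\ contains a kernel with $\bigO{k^3}$ vertices, which Natanzon, Shamir, and Sharan~\cite{NSS00} improved to $\bigO{k^2}$ in 1998. To our knowledge no better bound has been obtained since, and it is the one quoted in the recent work of Sheng, Bai, and Xiao on \textsc{Interval Completion}~\cite{SBX26}. The quadratic bound has a simple source. Call a vertex $u$ a witness for a non-edge $xy$ if $x,u,y$ are consecutive on an induced cycle. A non-edge with more than $2k$ witnesses has to be added. Once this is done, each of the $k$ edges of a solution may still have about $2k$ witnesses. To go below $k^2$, one has to deal with non-edges that have many witnesses, but too few to be forced by the budget. In this paper we do so, and obtain a kernel with $\bigO{k^{3/2}}$ vertices (see Table~\ref{table:1}).

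\begin{table}[ht]
\centering
\begin{tabular}{l|c}
\hline
kernel & number of vertices \\
\hline
Kaplan, Shamir, and Tarjan~\cite{KST99} & $\bigO{k^3}$ \\
Natanzon, Shamir, and Sharan~\cite{NSS00} & $\bigO{k^2}$ \\
this paper (Theorem~\ref{th:main}) & $\bigO{k^{3/2}}$ \\
\hline
\end{tabular}
\caption{Kernels for \mfi.}\label{table:1}
\end{table}

\subsection{Brief Overview of the Algorithm}
A solution touches at most $2k$ vertices, so our task is to bound the number of untouched ones. Our approach has a loose analogue in the paw-free kernel~\cite{ELS20}, which combines two arguments. First, a large set of twins contains an untouched vertex, and such a vertex constrains the solution around it. Second, a solution that reaches through several distance layers spends enough on the way to pay for a crude repair of quadratic cost. In our setting, both the twins and the layers correspond to \emph{chains}: sequences of vertices with $N[u_0]\supseteq N[u_1]\supseteq\cdots$.

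The input need not contain long chains, so we begin by creating them. If an edge $uv$ lies on no induced cycle of length at least four, we replace $N[u]$ and $N[v]$ by their union and their intersection. This operation is due to Kelmans~\cite{Kel81}. We prove that on such an edge it preserves the optimum exactly. Afterwards, the untouched vertices of any solution form a rooted forest whose downward paths are chains.

We then limit how far a solution needs to reach into a chain. Suppose that it touches $u_0,\dots,u_{j-1}$ but not $u_j$, so that it spends at least $j$ edges on the chain. We keep the solution on $N[u_j]$, adapt it outside $N[u_0]$ by contracting edges, and rebuild it in between with the approximation algorithm of~\cite{NSS00}. If the part in between can be handled with $\delta$ edges, rebuilding costs $\bigO{\delta^2}$. When this is at most $j/2$ for every possible $j$, we may add all non-edges witnessed by $u_0$.

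In a reduced yes-instance, every maximal downward path in the forest therefore leaves behind $\Omega(\sqrt{j})$ solution edges within its first $j$ steps, for some $j\le k$. This allows $\bigO{\sqrt{k}}$ vertices per solution edge, and gives the bound.

\section{Preliminaries}
All graphs are finite and simple. For a vertex set $X$, we write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Neighborhoods without a subscript are taken in the graph $G$ of the current instance. A \emph{hole} is an induced cycle of length at least four.

A \emph{triangulation} of $G$ is a chordal graph $H$ with $V(H)=V(G)$ and $E(H)\supseteq E(G)$. The edges in $E(H)\setminus E(G)$ are its \emph{fill edges}. A vertex is \emph{touched} if it is incident to a fill edge, and \emph{untouched} otherwise. A \emph{solution} of $(G,k)$ is a triangulation with at most $k$ fill edges.

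\smallskip
\noindent\emph{Kernelization:} A \emph{kernel} is a polynomial time algorithm that maps $(G,k)$ to an equivalent instance whose size is bounded by a function of $k$. We describe ours by reduction rules. A rule is \emph{safe} if its output has a solution exactly when its input has one. Answering \emph{yes} or \emph{no} stands for returning a fixed instance with that answer.

\smallskip
\noindent\emph{Chordal graphs:} We rely on two published results.

\begin{theorem}[Gavril~\cite{Gav74}]\label{th:subtrees}
A graph is chordal if and only if it is the intersection graph of a family of subtrees of a tree.
\end{theorem}

\begin{theorem}[Natanzon, Shamir, and Sharan~\cite{NSS00}]\label{th:approx}
There is a deterministic polynomial time algorithm that, given a graph, computes a triangulation with at most $8f^2$ fill edges, where $f$ is the minimum number of fill edges in a triangulation of that graph.
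\end{theorem}

By Theorem~\ref{th:subtrees}, chordal graphs are closed under taking induced subgraphs, contracting edges, and adding a universal vertex. Moreover, if the common vertices of two chordal graphs form a clique $Q$ in both, then their union is chordal, because a clique cannot separate two vertices of a hole. We call this \emph{gluing along $Q$}, and allow $Q$ to be empty.

\begin{lemma}\label{lem:boundary}
Let $v$ be a vertex of a chordal graph $H$, and let $K$ be a connected vertex set of $H-N_H[v]$. Then $N_H(K)\cap N_H(v)$ is a clique of $H$.
\end{lemma}

\begin{proof}
If two vertices $x,y$ of this set were non-adjacent, then a shortest $x$--$y$ path with interior in $K$ would form a hole with $v$.
\end{proof}

A \emph{block} of a vertex $u$ is the vertex set of a component of $G-N[u]$. The \emph{demand} $D(u)$ is the set of non-adjacent pairs that are contained in $N(C)$ for some block $C$ of $u$. These are the non-edges witnessed by $u$. The sets $N(C)$ go back to Lekkerkerker and Boland~\cite{LB62}, and turning them into cliques is the basic step of the triangulation algorithm of Berry et al.~\cite{BBHSV06}.

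\begin{lemma}\label{lem:demand}
Let $u$ and $v$ be vertices of $G$.
\begin{enumerate}
\item[(i)] If $u$ is untouched in a triangulation $H$, then $D(u)\subseteq E(H)$.
\item[(ii)] If $uv$ is an edge of a hole, then $v$ belongs to a pair of $D(u)$.
\item[(iii)] If $N[v]\subseteq N[u]$, then every block of $u$ is contained in a block of $v$, and every pair of $D(u)$ that is contained in $N[v]$ belongs to $D(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we have $N_H[u]=N[u]$, so Lemma~\ref{lem:boundary} applies to each block of $u$. For (ii), let $y$ be the other neighbor of $u$ on the hole. The vertices of the hole other than $v,u,y$ lie in one block of $u$, so $vy\in D(u)$. For (iii), a block $C$ of $u$ is connected and avoids $N[v]$. Hence it lies in a block $C'$ of $v$, and $N(C)\cap N[v]\subseteq N(C')$.
\end{proof}

\section{Reduction Rules}

Let $(G,k)$ be an instance with $k\ge 1$. Our first two rules are known. The first discards a vertex that lies on no hole (see~\cite{BHV11,NSS00}), and the second is the sunflower rule for $4$-cycles (see~\cite{BP13}). We include the short proofs.

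\begin{rrule}\label{rule:vertex}
If $D(u)=\emptyset$ for a vertex $u$, then delete $u$.
\end{rrule}

\begin{proof}[Proof of Safeness]
A solution for $G$ restricts to one for $G-u$. Conversely, let $H$ be a solution for $G-u$. Add $u$ to $H[N(u)]$ as a universal vertex. For each block $C$ of $u$, the set $N(C)$ is a clique of $G$, and we glue on $H[N[C]]$ along it. The result is a triangulation of $G$ all of whose fill edges are fill edges of $H$.
\end{proof}

\begin{rrule}\label{rule:squares}
If $x$ and $y$ are non-adjacent and $N(x)\cap N(y)$ contains more than $k$ non-adjacent pairs, then add the edge $xy$ and decrease $k$ by one.
\end{rrule}

\begin{proof}[Proof of Safeness]
Each of these pairs induces a $4$-cycle with $x$ and $y$. A triangulation that omits $xy$ must contain all of them, so every solution contains $xy$.
\end{proof}

The third rule is the one that creates chains. For an edge $uv$ of a graph $J$, let $J^{uv}$ be obtained by replacing the edge $vz$ with $uz$ for every $z\in N_J[v]\setminus N_J[u]$. In $J^{uv}$, the closed neighborhood of $u$ is $N_J[u]\cup N_J[v]$, and that of $v$ is $N_J[u]\cap N_J[v]$. The number of edges does not change.

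\begin{lemma}\label{lem:shift}
If $uv\in E(G)$ and $H$ is a triangulation of $G$, then $H^{uv}$ is a triangulation of $G^{uv}$ with the same number of fill edges.
\end{lemma}

\begin{proof}
The description by union and intersection shows that $G^{uv}$ is a subgraph of $H^{uv}$, and both edge counts are preserved. Represent $H$ by subtrees $T_z$ of a tree. Since $T_u$ and $T_v$ meet, both $T_u\cup T_v$ and $T_u\cap T_v$ are subtrees. By the Helly property of subtrees, $T_z$ meets $T_u\cap T_v$ exactly when it meets both $T_u$ and $T_v$. Using $T_u\cup T_v$ for $u$ and $T_u\cap T_v$ for $v$ therefore represents $H^{uv}$.
\end{proof}

\begin{rrule}\label{rule:shift}
If an edge $uv$ lies on no hole, and neither of $N[u]$ and $N[v]$ contains the other, then replace $G$ by $G^{uv}$.
\end{rrule}

\begin{proof}[Proof of Safeness]
Let $G'=G^{uv}$. By Lemma~\ref{lem:shift}, a solution for $G$ gives one for $G'$.

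For the converse, let $W=N[u]\cap N[v]$. The graph $G-W$ has no path from $N[v]\setminus W$ to $N[u]\setminus W$, since a shortest such path would form a hole with $u$ and $v$. We can thus partition $V(G)\setminus W$ into sets $X\supseteq N[v]\setminus W$ and $Y\supseteq N[u]\setminus W$ with no edge of $G$ between them. The only difference between $G$ and $G'$ is that $u$ and $v$ have exchanged their neighborhoods in $X$.

Let $H'$ be a solution for $G'$. As $(G')^{uv}=G'$, Lemma~\ref{lem:shift} lets us replace $H'$ by $(H')^{uv}$. So we may assume that $L:=N_{H'}[v]$ is contained in $N_{H'}[u]$. Then $W\subseteq L$, and both $u$ and $v$ are universal in $H'[L]$. For every component $K$ of $H'-L$, the set $Q_K=N_{H'}(K)\cup\{u,v\}$ is a clique of $H'[L]$ by Lemma~\ref{lem:boundary}. Start from $H'[L]$, and for every $K$ glue on the following two graphs along $Q_K$:
\begin{itemize}
\item the graph $H'[(K\cap Y)\cup Q_K]$;
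\item the graph $H'[(K\cap X)\cup Q_K]$, with the names of $u$ and $v$ exchanged.
\end{itemize}
The resulting graph $H$ is chordal, has vertex set $V(G)$, and has at most $|E(H')|$ edges.

We check that $H$ contains $G$. An edge of $G$ that avoids $u$ and $v$ is an edge of $H'$ that does not join $X$ to $Y$, so it is kept. Edges from $u$ or $v$ to $L$ are present because both vertices are universal in $H'[L]$. Edges from $u$ or $v$ to $Y\setminus L$ are the same in $G$ and $G'$, and appear in the graphs of the first kind. Edges from $u$ or $v$ to $X\setminus L$ are exchanged between $G$ and $G'$, and appear in the graphs of the second kind. Finally, $|E(G)|=|E(G')|$, so $H$ has at most $k$ fill edges.
\end{proof}

All three rules can be tested in polynomial time. For the last one, note that $uv$ lies on a hole exactly when $G-W$ contains a path from $N[v]\setminus W$ to $N[u]\setminus W$.

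\section{Bounding the Reach of a Solution Along a Chain}

It is convenient to introduce a symbol $\bot$ with $N[\bot]=\emptyset$, which counts as untouched in every triangulation. A \emph{chain} is a sequence $u_0,\dots,u_m$ of distinct elements of $V(G)\cup\{\bot\}$ such that $u_0\neq\bot$ and
\[
N[u_0]\supseteq N[u_1]\supseteq\dots\supseteq N[u_m].
\]
Only the last element can be $\bot$, and the vertices of a chain form a clique.

Let $u$ be a vertex, and let $v\in V(G)\cup\{\bot\}$ satisfy $N[v]\subseteq N[u]$. Define $J(u,v)$ to be the graph obtained from $G[N[u]]$ by adding all pairs of $D(u)$ and turning $N[v]$ into a clique. Let $R(u,v)$ be the triangulation of $J(u,v)$ computed by Theorem~\ref{th:approx}. The \emph{price} $\pi(u,v)$ is the number of edges of $R(u,v)$ that are neither edges of $G$ nor contained in $N[v]$. In particular,
\begin{equation}\label{eq:price}
|\{e\in D(u): e\not\subseteq N[v]\}|\le\pi(u,v).
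\end{equation}
A chain $u_0,\dots,u_m$ is \emph{cheap} if $2\pi(u_0,u_j)\le j$ for every $j\in\{1,\dots,m\}$.

\begin{rrule}\label{rule:chain}
If there is a cheap chain $u_0,\dots,u_m$ with $u_m=\bot$ or $m\ge k$, then add all pairs of $D(u_0)$ as edges and decrease $k$ by $|D(u_0)|$.
\end{rrule}

The safeness of this rule rests on the following exchange argument. Its second step makes a separator complete by contracting edges, in the spirit of the safe separators for treewidth of Bodlaender and Koster~\cite{BK06}.

\begin{lemma}\label{lem:exchange}
Let $u_0,\dots,u_m$ be a cheap chain, and let $H$ be a triangulation in which some element of the chain is untouched. Then $G$ has a triangulation that contains $D(u_0)$ and has no more fill edges than $H$.
\end{lemma}

\begin{proof}
Let $j$ be the smallest index for which $u_j$ is untouched. If $j=0$, then $H$ itself works by Lemma~\ref{lem:demand}(i). Assume $j\ge1$, and write $u=u_0$, $v=u_j$, and $R=R(u,v)$. Let $F$ be the set of fill edges of $H$, and let $M=D(u)\setminus E(H)$. By Lemma~\ref{lem:demand}(i) and~(iii), no pair of $M$ is contained in $N[v]$. Hence $|M|\le\pi(u,v)$ by~\eqref{eq:price}. Note also that no vertex of the chain belongs to $N[C]$ for a block $C$ of $u$, because its closed neighborhood is contained in $N[u]$.

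\smallskip
\noindent\emph{Step 1: inside $N[u]$.}
We construct a triangulation $H_0$ of $G[N[u]]$. If $v=\bot$, let $H_0=R$. Otherwise, start from $H[N[v]]$, and for every block $C'$ of $v$ glue on $R[N[C']\cap N[u]]$ along $N(C')$. This is possible because $N(C')$ is a clique in $H$ by Lemma~\ref{lem:demand}(i), and a clique in $R$ as a subset of $N[v]$. Every edge of $G[N[u]]$ lies in one of the glued graphs.

For each block $C$ of $u$, the set $N(C)$ is a clique in $R$. It is also a clique in $H_0$: when $v\ne\bot$, Lemma~\ref{lem:demand}(iii) gives a block $C'$ of $v$ with $N(C)\subseteq N[C']\cap N[u]$. Thus $H_0$ contains $D(u)$. If $F_1$ denotes the set of edges of $F$ contained in $N[v]$, then $H_0$ has at most $|F_1|+\pi(u,v)$ fill edges.

\smallskip
\noindent\emph{Step 2: outside $N[u]$.}
We first give each pair of $M$ its own common neighbor on the chain. For $e\in M$, let $i(e)$ be the smallest index with $e\not\subseteq N[u_{i(e)}]$, so that $1\le i(e)\le j$. List $M$ as $e_1,\dots,e_{|M|}$ in non-decreasing order of $i(e)$. None of $e_1,\dots,e_t$ is contained in $N[u_{i(e_t)}]$. By~\eqref{eq:price} and cheapness,
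\[
t\le\pi(u,u_{i(e_t)})\le i(e_t).
\]
Hence $e_t\subseteq N[u_{t-1}]$. As $u_{t-1}$ is not an end of $e_t$, it is adjacent in $G$ to both ends. Let $Z=\{u_0,\dots,u_{|M|-1}\}$.

Fix a block $C$ of $u$. Take the subgraph of $H$ induced by
\[
N[C]\cup\{u_{t-1}: e_t\subseteq N(C)\},
\]
and contract each of these vertices $u_{t-1}$ into one end of $e_t$, keeping the name of that end. This creates the edge $e_t$. We obtain a chordal graph $H_C$ on $N[C]$ that contains $H[N[C]]$ and in which $N(C)$ is a clique. Each new edge with an end $c\in C$ comes from its own edge of $H$ between $c$ and $Z$. That edge belongs to $F$, since $G$ has no edge between $C$ and $Z$.

Let $F_2$ be the set of edges of $F$ that have one end in some block $C$ of $u$ and the other end in $N[C]\cup Z$. Each such edge determines its block. The graphs $H_C$ therefore have, in total, at most $|F_2|$ fill edges with an end outside $N[u]$.

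\smallskip
\noindent\emph{Step 3: counting.}
Glue every $H_C$ to $H_0$ along $N(C)$. The result is a triangulation of $G$ that contains $D(u)$ and has at most $|F_1|+|F_2|+\pi(u,v)$ fill edges. The sets $F_1$ and $F_2$ are disjoint.

Each vertex $u_i$ with $|M|\le i<j$ is touched, so we can choose an edge of $F$ incident to it. These $j-|M|$ edges are distinct, because the chain is a clique of $G$. None is in $F_1$, because $N[v]\subseteq N[u_i]$. None is in $F_2$, because $u_i$ lies neither in $Z$ nor in any $N[C]$. Consequently,
\[
|F_1|+|F_2|+\pi(u,v)\le |F|-j+|M|+\pi(u,v)\le |F|-j+2\pi(u,v)\le|F|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:chainrule}
Reduction Rule~\ref{rule:chain} is safe and can be tested in polynomial time.
\end{lemma}

\begin{proof}
Let $H$ be a solution of $(G,k)$. A fill edge has at most one end in a clique of $G$, so at most $k$ vertices of the chain are touched. As $u_m=\bot$ or $m\ge k$, some element of the chain is untouched. Lemma~\ref{lem:exchange} gives a solution containing $D(u_0)$, which is a solution of the new instance. Conversely, a solution of the new instance is a solution of $(G,k)$.

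To find a suitable chain, try every vertex $u$ as $u_0$. List $u$ first, then the other vertices $v$ with $N[v]\subseteq N[u]$ by non-increasing degree, and $\bot$ last. The price $\pi(u,v)$ is computable in polynomial time and depends on $v$ only through $N[v]$. Vertices with equal closed neighborhoods are thus interchangeable, and it suffices to consider chains that follow the list.

Let $\ell(v)$ be the largest $m$ for which such a chain $u=u_0,\dots,u_m=v$ is cheap, or $-\infty$ if there is none. Then $\ell(u)=0$. For a later element $v$, let $p$ be the maximum of $\ell(v')+1$ over all earlier $v'$ with $N[v']\supseteq N[v]$. We have $\ell(v)=p$ if $p\ge2\pi(u,v)$, and $\ell(v)=-\infty$ otherwise. The rule applies with $u_0=u$ exactly when $\ell(\bot)$ is finite or $\ell(v)\ge k$ for some $v$.
\end{proof}

\section{Bounding the Untouched Vertices}

Throughout this section, $(G,k)$ is an instance with $k\ge1$ to which none of the four rules applies. We assume that it has a solution $H$, and let $F$ be the set of fill edges of $H$. The solution is used only in the analysis. For an untouched vertex $u$, and also for $u=\bot$, let
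\[
F(u)=\{e\in F: e\subseteq N[u]\}.
\]
We begin by setting aside a small number of vertices.

\begin{lemma}\label{lem:aside}
There is a set $U$ of untouched vertices with $|V(G)\setminus U|\le 2k+2k\sqrt{2k}$ such that $F(u)\cap F(v)=\emptyset$ for all distinct non-adjacent $u,v\in U$.
\end{lemma}

\begin{proof}
For $xy\in F$, choose a maximal family of disjoint non-adjacent pairs among the untouched common neighbors of $x$ and $y$, and let $\nu$ be its size. The untouched vertices induce the same graph in $G$ and $H$, so no two of the chosen pairs induce a $4$-cycle. Hence there is a further non-adjacent pair between any two of them. Since Reduction Rule~\ref{rule:squares} does not apply, $\nu+\binom{\nu}{2}\le k$, and so $\nu\le\sqrt{2k}$.

Let $U$ consist of the untouched vertices that belong to no chosen pair for any $xy\in F$. At most $2k$ vertices are touched, which gives the size bound. By maximality, the common neighbors in $U$ of the ends of any fill edge form a clique. This is the second claim.
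\end{proof}

\begin{lemma}\label{lem:forest}
There is a rooted forest on $U$ in which two vertices are in the ancestor relation exactly when they are adjacent in $G$, and $N[v]\subseteq N[u]$ whenever $u$ is an ancestor of $v$.
\end{lemma}

\begin{proof}
Let $u,v\in U$ be adjacent. If $uv$ were on a hole, then $v$ would be touched by Lemma~\ref{lem:demand}(i) and~(ii). Since Reduction Rule~\ref{rule:shift} does not apply, one of $N[u]$ and $N[v]$ contains the other.

Order $U$ by non-increasing degree, and declare $u$ an ancestor of $v$ if $u$ precedes $v$ and is adjacent to it. In that case $N[v]\subseteq N[u]$. This inclusion shows that the relation is transitive and that any two ancestors of a vertex are adjacent. The ancestors of each vertex are thus totally ordered, so the relation comes from a rooted forest.
\end{proof}

We fix this forest. The sets $F(u)$ shrink along downward paths, and by Lemma~\ref{lem:aside} they are disjoint for two vertices neither of which is an ancestor of the other. They also control the prices.

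\begin{lemma}\label{lem:pricebound}
If $u\in U$ and $v$ is a descendant of $u$ or $\bot$, then $\pi(u,v)\le8\,|F(u)\setminus F(v)|^2$.
\end{lemma}

\begin{proof}
Let $\delta=|F(u)\setminus F(v)|$, and let $d$ be the number of pairs of $D(u)$ not contained in $N[v]$. By Lemma~\ref{lem:demand}(i), these $d$ pairs belong to $F(u)\setminus F(v)$.

Let $H^*$ be obtained from $H[N[u]]$ by turning $N[v]$ into a clique. This graph is chordal. For $v=\bot$ there is nothing to prove. Otherwise $N_H[v]=N[v]$, so by Lemma~\ref{lem:boundary} each component of $H[N[u]]-N[v]$ attaches to a clique of $H[N[v]]$. Hence $H^*$ arises by gluing induced subgraphs of $H$ to a complete graph.

Now $H^*$ is a triangulation of $J(u,v)$ that adds $\delta-d$ edges to it. Theorem~\ref{th:approx} gives $\pi(u,v)\le d+8(\delta-d)^2\le8\delta^2$.
\end{proof}

To count the vertices of the forest, we use the function
\[
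\psi(x)=\begin{cases}
64x^2 & \text{if } 0\le x\le s,\\
16\sqrt{k}\,x-k & \text{if } x\ge s,
\end{cases}
\qquad\text{where } s=\sqrt{k}/8 .
\]
The two expressions and their derivatives agree at $s$. So $\psi$ is increasing and convex, and $\psi(0)=0$. In particular, $\psi$ is superadditive, and $\psi(x)\le\frac{x}{y}\psi(y)$ whenever $0\le x\le y$ and $y>0$.

\begin{lemma}\label{lem:psi}
If $0\le a\le b$, then $\psi(a+b)\ge\psi(a)+\psi(b)+\min\{64a^2,k\}$.
\end{lemma}

\begin{proof}
By convexity, $\psi(a+b)-\psi(b)\ge\psi(2a)-\psi(a)$, so it suffices to bound $\psi(2a)-2\psi(a)$ from below. This difference equals $128a^2$ if $a\le s/2$, and $k$ if $a\ge s$. If $a=ts$ with $1/2\le t\le1$, it equals $k(4t-1-2t^2)$. This is at least $kt^2=64a^2$, since $(3t-1)(1-t)\ge0$.
\end{proof}

\begin{lemma}\label{lem:count}
$|U|\le16k^{3/2}-k$.
\end{lemma}

\begin{proof}
We show, by induction on the size of the subtree, that the subtree rooted at any $u\in U$ has at most $\psi(g)$ vertices, where $g=|F(u)|$. The sets $F(r)$ of the roots $r$ are disjoint, so superadditivity then gives $|U|\le\psi(k)=16k^{3/2}-k$.

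Start at $u_0=u$, and let $u_{i+1}$ be a child of $u_i$ that maximizes $|F(u_{i+1})|$. On reaching a leaf, append $\bot$. This gives a chain $u_0,\dots,u_m=\bot$. Since Reduction Rule~\ref{rule:chain} does not apply, its prefix ending at index $\min\{m,k\}$ is not cheap. So there is an index $j$ with $1\le j\le \min\{m,k\}$ and $j<2\pi(u,u_j)$. With $\delta=|F(u)\setminus F(u_j)|$, Lemma~\ref{lem:pricebound} gives
\begin{equation}\label{eq:j}
j\le\min\{16\delta^2,k\}.
\end{equation}

Remove $u_0,\dots,u_{j-1}$ from the subtree of $u$. What remains is the subtree of $u_j$, which is empty if $u_j=\bot$, and the subtrees rooted at the children $z_1,\dots,z_q$ of $u_0,\dots,u_{j-1}$ that are not on the chain. Let $a_i=|F(z_i)|$. The sets $F(z_i)$ are disjoint subsets of $F(u)\setminus F(u_j)$, so $\sum_i a_i\le\delta$. Moreover $a_i\le g/2$, because $z_i$ has a sibling on the chain whose set is at least as large as $F(z_i)$ and disjoint from it. By induction, the number of remaining vertices is at most
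\[
\rho=\psi(g-\delta)+\sum_{i=1}^{q}\psi(a_i).
\]

If $\delta\le g/2$, then superadditivity and Lemma~\ref{lem:psi} give
\[
\rho\le\psi(g-\delta)+\psi(\delta)\le\psi(g)-\min\{64\delta^2,k\}.
\]
If $\delta>g/2$, then the numbers $g-\delta,a_1,\dots,a_q$ are all at most $g/2$, and their sum is at most $g$. Convexity and Lemma~\ref{lem:psi} give
\[
\rho\le2\psi(g/2)\le\psi(g)-\min\{16g^2,k\}.
\]
Since $\delta\le g$, inequality~\eqref{eq:j} yields $j+\rho\le\psi(g)$ in both cases.
\end{proof}

\section{Main Result}

It remains to put the rules together.

\begin{theorem}\label{th:main}
\mfi\ has a deterministic kernel that maps an instance with parameter $k\ge1$ to an instance with at most $20k^{3/2}$ vertices and parameter at most $k$.
\end{theorem}

\begin{proof}
The algorithm repeatedly applies the first of Reduction Rules~\ref{rule:vertex}--\ref{rule:chain} that is applicable. If the parameter becomes negative, it answers \emph{no}. If the parameter becomes zero, it answers according to whether the graph is chordal. All rules are safe, and none increases the parameter.

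Let $n$ be the number of vertices of the input. Each application takes polynomial time, and we bound their number. Reduction Rule~\ref{rule:vertex} is applied at most $n$ times. Reduction Rule~\ref{rule:chain} is reached only when all demands are non-empty, so both it and Reduction Rule~\ref{rule:squares} decrease the number of non-adjacent pairs. No rule increases this number, so these two rules are applied at most $n^2$ times. Reduction Rule~\ref{rule:shift} replaces two incomparable closed neighborhoods by their union and intersection, and preserves all other degrees. It therefore strictly increases $\sum_{z}|N[z]|^2$, which is at most $n^3$. So it is applied at most $n^3$ times in a row, and the algorithm runs in polynomial time.

Suppose that we reach an instance $(G',k')$ with $k'\ge1$ to which no rule applies. If it has a solution, then Lemmas~\ref{lem:aside} and~\ref{lem:count} give
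\[
|V(G')|\le k'+(16+2\sqrt2)\,(k')^{3/2}\le20\,(k')^{3/2}.
\]
The algorithm answers \emph{no} if $G'$ has more than $20(k')^{3/2}$ vertices, and returns $(G',k')$ otherwise.
\end{proof}

\section{Conclusion}
We have shown that \mfi\ has a kernel with $\bigO{k^{3/2}}$ vertices. Whether a linear number of vertices suffices remains open. Our analysis loses a factor of $\sqrt{k}$ in two places. Lemma~\ref{lem:aside} sets aside $\bigO{\sqrt{k}}$ common neighbors for every fill edge, and Lemma~\ref{lem:pricebound} pays for the quadratic guarantee of Theorem~\ref{th:approx}. Lemma~\ref{lem:exchange} holds for any choice of the triangulations $R(u,v)$, so a better approximation algorithm would directly strengthen Reduction Rule~\ref{rule:chain}. For the first loss, a natural step would be an exchange argument that treats several chains at once.

\end{document}
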